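\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\crr}{cr}

\title{Hyperbolic manifolds are not extremal in Gromov's main inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge 11$, we construct closed Einstein manifolds of Ricci curvature $-(n-1)$ that have more simplicial volume per unit volume than hyperbolic manifolds.
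\end{abstract}

\maketitle

\section{Introduction}

Gromov's main inequality says that an oriented closed Riemannian $n$-manifold with $\Ric\ge-(n-1)$ satisfies $\|M\|\le (n-1)^n\, n!\cdot\vol(M)$, where $\|M\|$ is the simplicial volume~\cite{vbc}. Hyperbolic manifolds satisfy $\|M\|=\vol(M)/v_n$, where $v_n$ is the volume of the regular ideal simplex in $\hyp^n$~\cite{vbc,thurston}. This leaves the basic question whether hyperbolic manifolds are extremal, i.e., whether
\begin{equation}\label{eq:sharp}
\Ric\ge-(n-1)\quad\Longrightarrow\quad \|M\|\le\frac{\vol(M)}{v_n}.
\end{equation}

This sharp form holds in dimension~$2$ by Gauss--Bonnet, and in dimension~$3$ by the work of Perelman and Soma~\cite{kl,soma}. Besson, Courtois, and Gallot proved it in all dimensions for manifolds that admit a hyperbolic metric~\cite{bcg}. Gromov also proposed a scalar curvature version of the main inequality~\cite{large}; a proof with some dimensional constant was announced recently~\cite{openai}. We show that \eqref{eq:sharp} is false.

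\begin{thm}\label{mainthm}
Let $n\ge11$ and $\eps>0$. There is an oriented closed connected Riemannian $n$-manifold $(M,g)$ with $\Ric=-(n-1)g$, with sectional curvature in $[-1-\eps,-1+\eps]$, and with
\[ \|M\|>\frac{\vol(M)}{v_n}. \]
\end{thm}

These manifolds have scalar curvature $-n(n-1)$ and, by Bishop's inequality, volume entropy at most $n-1$. So the hyperbolic constant also fails in the scalar curvature and entropy versions of the inequality. The dimensions $4\le n\le10$ remain open.

A related argument is the computation of cubical simplicial volume by L\"oh, Pagliantini, and Waeber~\cite{lpw}. Following Thurston, they bound it from below by straightening and from above by smearing a large model polytope. They stress that the smeared chain is a cycle only because each face of the model is fixed by a reflection. Our proof runs in the opposite direction: a cycle that comes close to the straightening bound has to be close to a smearing, and Weyl curvature prevents the reflected faces from matching. The proof has four steps:
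\begin{itemize}
\item We construct Einstein manifolds whose Weyl tensor $W$ is small but not zero (Section~\ref{sec:einstein}).
\item We show that every fundamental cycle $z$ satisfies
\[ v_n|z|_1\ge\vol(M)+\E/C-C\|W\|_2^2,\]
where $\E$ is the total squared deviation of its simplices from regular ones (Sections~\ref{sec:straight} and~\ref{sec:smear}).
\item We turn the cancellation of faces into a linear equation for these deviations, which has no square integrable solution (Section~\ref{sec:links}).
\item We deduce that $\E/\|W\|_2^2$ cannot stay bounded (Section~\ref{sec:proof}).
\end{itemize}

The second step is a quantitative version, in variable curvature, of Jungreis' theorem that efficient cycles of hyperbolic manifolds converge to the smearing~\cite{jungreis}. It relies on the local spectral gap theorem of Boutonnet, Ioana, and Salehi Golsefidy~\cite{bisg}. The first step follows Gromov--Thurston~\cite{gt}, Fine--Premoselli~\cite{fp}, and Hamenst\"adt--J\"ackel~\cite{hj}, but uses cone angles close to $2\pi$.

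\subsection*{Organisation of this article}
Section~\ref{sec:sv} collects facts on regular simplices, and Sections~\ref{sec:einstein}--\ref{sec:proof} carry out the four steps. Throughout, $n\ge11$ is fixed. Positive constants $C$ and $\kappa$ depend only on $n$ unless stated otherwise.

\section{Simplicial volume and regular simplices}\label{sec:sv}

The \emph{simplicial volume} $\|M\|$ is the infimum of the $\ell^1$-norms of the real singular fundamental cycles of $M$.

\begin{thm}[maximal simplices~\cite{hm}]\label{thm:hm}
Every geodesic simplex in $\overline{\hyp^n}$ has volume at most $v_n$, with equality exactly for the regular ideal ones.
\end{thm}

\subsection{Reflections}
We identify $G:=\Isom^+(\hyp^n)$ with the oriented orthonormal frame bundle of $\hyp^n$. Let $o=(o_0,\dots,o_n)$ be a positively oriented regular simplex in $S^{n-1}=\partial\hyp^n$. Permutations of its vertices are realised by isometries. Let $r_i$ be the reflection in the face opposite to $o_i$. Let $S\subset G$ consist of the even permutations and of the elements $r_i\circ(k\,l)$ with $i,k,l$ distinct.

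\begin{lem}[density]\label{lem:dense}
The set $S$ generates a dense subgroup of $G$ that has rational matrices in a suitable basis of $\R^{n,1}$. The elements $r_i\circ(k\,l)$ with $i,k,l\ge4$ generate a dense subgroup of the stabiliser of $(o_0,\dots,o_3)$.
\end{lem}
\begin{proof}
In the basis $\hat o_k=(1,o_k)$, the reflection $r_i$ replaces $\hat o_i$ by $\frac2{n-1}\sum_{k\ne i}\hat o_k-\hat o_i$. The groups contain the rotations $r_ir_j$ (with $i,j\ge4$ in the second case). Their angle $2\arccos\frac1{n-1}$ is an irrational multiple of $\pi$. Hence the Lie algebras of the closures contain the exterior products of the corresponding face normals, and these span the required Lie algebras.
\end{proof}

\subsection{Non-degeneracy of the maximum}
For $a\in(S^{n-1})^{n+1}$, let $V(a)$ be the signed volume of the ideal simplex $a$, and let $\eta(a)$ be the distance from $a$ to $\SO(n)\cdot o$.

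\begin{lem}\label{lem:hessian}
There is $\eta_0>0$ such that $V(a)\le v_n-\kappa\,\eta(a)^2$ whenever $\sum_i a_i=0$ and $\eta(a)\le\eta_0$.
\end{lem}
\begin{proof}
For $i\neq j$ write $1-\langle a_i,a_j\rangle=\frac{n+1}n(1+\gamma_{ij})$, and put $\gamma_{ii}=0$. Then $\gamma$ has zero row sums and $|\gamma|$ is comparable to $\eta(a)$. Let $P=\sum_{i<j}\lambda_i\lambda_j$ and $X=\sum_{i<j}\gamma_{ij}\lambda_i\lambda_j$. Let $\mathbb E$ be the expectation for the density proportional to $e^{-P}$ on $\R_{\ge0}^{n+1}$. Integrating $e^{\langle x,x\rangle/2}$ over the cone on the simplex in $\R^{n,1}$ gives
\[ \log\frac{V(a)}{v_n}=\tfrac12\log\det(1-\gamma)+\log\mathbb E e^{-X}
=-\tfrac14\tr\gamma^2+\tfrac12\mathbb EX^2+O(|\gamma|^3).\]
The matrices $\gamma$ form an irreducible representation of the symmetric group. So it suffices to treat $X=(\lambda_0-\lambda_1)(\lambda_2-\lambda_3)$, for which $\tr\gamma^2=8$. Choose $k\ge n/2$ disjoint pairs of indices. The squares of the $\binom k2$ corresponding copies of $X$ add up to at most $P^2$. By homogeneity, $\mathbb EP^2=(n+1)(n+3)/4$. Thus
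\[\mathbb EX^2\le\frac{2(n+1)(n+3)}{n(n-2)}<4.\qedhere\]
\end{proof}

\section{Almost hyperbolic Einstein manifolds}\label{sec:einstein}

From now on, \emph{Einstein} means $\Ric=-(n-1)g$. The curvature tensor is then that of constant curvature $-1$ plus the Weyl tensor $W$.

\subsection{The model tube}
For small $t$, the metric
\[ g_t=\frac{du^2}{U_t}+U_t\,d\theta^2+u^2g_{\hyp^{n-2}},\qquad U_t=u^2-1+t\,u^{3-n},\]
is Einstein~\cite{fp}. It closes up smoothly at the zero $u_t\approx1$ of $U_t$ if $\theta$ has period $4\pi/((n-1)u_t-(n-3)/u_t)$. This period is a local diffeomorphism in $t$, with value $2\pi$ at $t=0$. The metric $g_0$ is that of $\hyp^n$, with $u=\cosh d(\cdot,\hyp^{n-2})$.

The tensor $W_*:=\frac d{dt}\big|_{0}W(g_t)$ on $\hyp^n$ satisfies the second Bianchi identity and is invariant under $H:=\Isom^+(\hyp^{n-2})\subset G$. Its norm is a positive multiple of $u^{1-n}$.

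\subsection{Closed examples}

\begin{prop}\label{prop:examples}
There is a sequence of oriented closed connected Einstein $n$-manifolds $M$, with numbers $0\ne t\to0$ and closed manifolds $\Sigma=\Lambda\backslash\hyp^{n-2}$, $\Lambda\subset H$, with the following properties:
\begin{enumerate}
\item We have $\|W\|_\infty\le C|t|$ and $\|W\|_2^2\le Ct^2\vol(\Sigma)$.
\item Tubes around $\Sigma$ in $\Lambda\backslash\hyp^n$, of radii tending to $\infty$, embed into $M$. Uniformly on each tube of fixed radius, the metrics converge in $C^2$ to $g_0$, and $W/t$ converges to $W_*$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Gamma\backslash\hyp^n$ be an oriented closed arithmetic manifold of simplest type. Rational hyperplanes are dense, and they and their intersections have cocompact stabilisers. Quasiconvex subgroups of $\Gamma$ are separable~\cite{bhw}. Choose rational hyperplanes $P_1,P_2$ that meet at an angle $\varphi\ne\pi/2$ close to $\pi/2$. Let $A_i\subset\Gamma$ be the side-preserving stabiliser of $P_i$, let $\Lambda=A_1\cap A_2$, and let $\Sigma=\Lambda\backslash(P_1\cap P_2)$. As in~\cite{hj}, we keep $\Sigma$ fixed while a parameter $R$ tends to $\infty$.

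By separability, $\Sigma$ embeds with an arbitrarily wide two-sided collar into finite covers $Y_i$ of $A_i\backslash P_i$. Put $Y=Y_1\cup_\Sigma Y_2$. Shortest paths in $\widetilde Y$ develop to broken geodesics with angles at least $\pi/3$ and long inner segments. So $\widetilde Y\to\hyp^n$ is injective and is a quasi-isometric embedding with uniform constants. In particular, $\pi_1(Y)$ is quasiconvex in $\Gamma$. By separability again, the $R$-neighbourhood of $Y$ in $\pi_1(Y)\backslash\hyp^n$ embeds into a finite cover of $\Gamma\backslash\hyp^n$, and we may assume that $\Sigma$ has an embedded tube of radius $R$.

Cut this cover along $Y$. Take four copies, indexed by $(\mathbb Z/2)^2$, and glue the faces coming from $Y_i$ according to the $i$-th generator. The result is an oriented hyperbolic cone manifold. It is singular along four copies of $\Sigma$, with cone angles $4\varphi$ and $4\pi-4\varphi$. Let $M$ be a component that contains a copy with angle $4\varphi$, and let $t$ correspond to this period. The parameter of the other angle has modulus at most $2|t|$.

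On each singular tube we use the model metric of the right period, and we cut off the term $tu^{3-n}$ between the radii $R-1$ and $R$. This gives smooth metrics $\bar g$ with curvature $-1+O(t)$. Their injectivity radius is bounded below and the derivatives of their curvature are bounded, independently of $R$. The tensor $\Ric(\bar g)+(n-1)\bar g$ is $O(e^{-(n-1)R})$ in $C^1$, and its support has volume $O(e^{(n-1)R})$. So it tends to $0$ in $C^{0,1/2}\cap L^2$.

We correct $\bar g$ in the usual way~\cite{fp,hj}. The Einstein operator in Bianchi gauge has linearisation
\[ h\longmapsto\tfrac12\nabla^*\nabla h-h+(\tr h)\,\bar g+O(t)\,h.\]
Koiso's Weitzenb\"ock formula gives $\|\nabla h\|_2^2\ge(n-O(t))\|h\|_2^2$ for trace-free $h$~\cite[Chapter~12]{besse}, so this operator is uniformly positive. By local elliptic estimates, it has a uniformly bounded inverse $C^{0,1/2}\cap L^2\to C^{2,1/2}\cap H^2$. For large $R$, the inverse function theorem yields a zero $\bar g+h$, with $h\to0$ in $C^{2,1/2}\cap H^2$. Its Ricci curvature is negative, so the gauge term vanishes and it is Einstein. Now let $\varphi\to\pi/2$, choosing $R$ large enough for each $\varphi$.
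\end{proof}

\section{Straightening in variable curvature}\label{sec:straight}

In this section and the next, $M$ is any oriented closed connected Einstein $n$-manifold for which $\eps:=\|W\|_\infty$ is sufficiently small. Since $\Delta W=\mathrm{Rm}*W$, the derivatives of $W$ at a point of $\widetilde M$ are bounded by the $L^2$-norm of $W$ on the unit ball around it. Total masses and integrals of $\pi_1(M)$-invariant objects are taken modulo $\pi_1(M)$. We put $\beta:=1/(8n)$ and $\vartheta:=1-\beta/20$, and we assume that the sectional curvature is at most $-\vartheta^2$.

\subsection{The volume cocycle}
For $y\in\widetilde M$ and $p\in\widetilde M\cup\partial\widetilde M$, let $u_p(y)\in T_y\widetilde M$ point towards $p$ and have length $\tanh d(y,p)$. Let $\chi\ge0$ be a smooth radial function on $\R^n$ of integral $1$, supported in the ball of radius $1/2$, with $\chi(0)>0$. For $\sigma=(p_0,\dots,p_n)$, let $K_y(\sigma)$ be the signed integral of $\chi$ over the affine simplex with vertices $u_{p_i}(y)$. It is the determinant of the vectors $(1,u_{p_i}(y))$ times a smooth non-negative function of these vectors. We set
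\[ c(\sigma):=\int_{\widetilde M}K_y(\sigma)\,dy.\]
In $\hyp^n$, the $u_p(y)$ are Klein coordinates centred at $y$, so $c$ is the signed volume.

If $K_y(\sigma)\ne0$, then $y$ has bounded distance from an edge of $\sigma$. Suppose that $y$ has distance at least $r$ from the vertices of $\sigma$ and from the centres of its triangles. Then the $u_{p_i}(y)$ form at most two clusters of diameter at most $Ce^{-\vartheta r}$, and therefore
\begin{equation}\label{eq:tail}
|K_y(\sigma)|\le Ce^{-\vartheta(n-1)r}\le Ce^{-9r}.
\end{equation}
In particular, $\int|K_y(\sigma)|\,dy\le C$.

\begin{lem}[ideal cycles]\label{lem:ideal}
Every fundamental cycle of $M$ gives an invariant alternating signed measure $z$ on the $(n+1)$-tuples of distinct points of $\partial\widetilde M$ with the following properties. Its mass $|z|$ is at most the $\ell^1$-norm of the cycle, forgetting any one vertex sends $z$ to $0$, and
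\begin{equation}\label{eq:degree}
\int K_y\,dz=1\quad\text{for almost every }y\in\widetilde M.
\end{equation}
In particular, $\int c\,dz=\vol(M)$.
\end{lem}
\begin{proof}
Replace each lifted simplex by the product of the visual measures of its vertices, and alternate. For the lifted cycle itself, \eqref{eq:degree} holds because $p\mapsto u_p(y)$ is an orientation-preserving homeomorphism onto the open unit ball. For every bounded Borel function $\psi$ on $M$, the function $\int\psi(y)K_y\,dy$ is a bounded invariant cocycle on $\widetilde M\cup\partial\widetilde M$. By the prism homotopy, its value does not change when the vertices are moved to infinity.
\end{proof}

We call such measures \emph{ideal fundamental cycles}. A tuple of at least three distinct ideal points $v_i$ has a unique \emph{barycentre} $x$, defined by $\sum_iu_{v_i}(x)=0$. We call $\sigma=(v_0,\dots,v_n)$ \emph{good} if $a=(u_{v_i}(x))_i$ satisfies $\eta(\sigma):=\eta(a)\le\eta_0$. The oriented frame $q$ at $x$ for which $qo$ is closest to $a$ is the \emph{frame of} $\sigma$.

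\begin{lem}\label{lem:gap}
If no permutation of $\sigma$ is good, then $|c(\sigma)|\le v_n-\kappa$. If $\sigma$ is good, then $c(\sigma)>0$, and $K_y(\sigma)\ge\kappa$ for $y$ within distance $\kappa$ of the barycentre.
\end{lem}
\begin{proof}
Take a sequence of tuples with $\eps\to0$, and pass to pointed limits at the centres of their triangles. All limit spaces are $\hyp^n$. Wherever two limit vertices coincide, $K$ tends to $0$. By \eqref{eq:tail}, either $c\to0$, or the tuples converge to a tuple of distinct points and $c$ converges to its volume. The claims follow from Theorem~\ref{thm:hm}, with $\eta_0$ chosen small.
\end{proof}

\subsection{Dependence on the curvature}
A frame $q$ gives polar coordinates $(r,a)\mapsto\exp(r\,qa)$, which we view as a chart $\hyp^n\to\widetilde M$. We compare vectors and frames by radial parallel transport. In this chart the metric is $g_0+h_q$, where $h_q$ has no radial components. Let $W_a(s)$ be the trace-free operator $W(\cdot,\partial_r)\partial_r$ at $(s,a)$. The Jacobi equation gives $h_q=B^*B-1$, where
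\begin{equation}\label{eq:jacobi}
B(r)=1-\int_0^r k(r,s)W_a(s)B(s)\,ds,\qquad k(r,s)=\frac{\sinh(r-s)\sinh s}{\sinh r}\le\frac12 .
\end{equation}
The linear part of $h_q$ is $h^\lin_q(r,a):=-2\int_0^rk(r,s)W_a(s)\,ds$. For distinct $a,b\in S^{n-1}$ we put
\[ \ell_q(a,b):=\lim_{r\to\infty}\bigl(d(\exp(r\,qa),\exp(r\,qb))-2r\bigr),\qquad
\dot\ell^{\,W}_q(a,b):=\frac12\int h_q^\lin(\dot\gamma,\dot\gamma).\]
Here $\gamma$ is the hyperbolic geodesic from $a$ to $b$, and the integrand is $O(\eps re^{-2r})$. In $\hyp^n$, we have $\ell_q(a,b)=\ell^0(a,b):=\log\frac{1-\langle a,b\rangle}2$.

For a tuple $a$ of $n+1$ unit vectors at a point $x$, let $w_j(a)$ be the supremum of $|W|$ over the $C_0$-neighbourhood of the segments $\exp([0,j]a_i)$. Here $C_0$ is a large constant depending only on $n$. We put
\[ \err(a):=\sum_{j\ge1}e^{-(2-\beta)j}w_j(a).\]
We identify $a$ with the tuple of endpoints at infinity.

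\begin{lem}[expansion]\label{lem:expansion}
On the bundle of tuples with $\eta(a)\le2\eta_0$ we have:
\begin{enumerate}
\item $c=V+\sum_{j\ge1}\Lambda_j$, where $|D^k\Lambda_j|\le Ce^{(k-2+\beta)j}w_j$ for $k=0,1,2$.
\item $\bigl|\int\Lambda_j(qo)\,dq\bigr|\le Ce^{-(2-\beta)j}\int w_j(qo)^2\,dq$, where $q$ runs over the frames at a single point.
\item $|\ell_q-\ell^0|\le C\err(a)$ on pairs of entries of $a$. If $y$ has bounded distance from one of the rays and $r=d(x,y)$, then the vectors $u_{a_i}(y)$ differ from their hyperbolic values by at most $Ce^{2r}\err(a)$.
\end{enumerate}
Moreover, uniformly on pairs whose angle is bounded below,
\begin{equation}\label{eq:ell}
\ell_q=\ell^0+\dot\ell^{\,W}_q+o(\eps)\qquad\text{as }\eps\to0.
\end{equation}
\end{lem}
\begin{proof}
Put $p_i^j=\exp(ja_i)$. Let $F^j$ be one of the quantities
\[ c(p^j_0,\dots,p^j_n),\qquad d(p_i^j,p_l^j)-2j,\qquad u_{p_i^j}(y),\]
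and let $D_j=F^j-F^{j-1}$. In the first case, $\Lambda_j$ is $D_j$ minus its hyperbolic value. In the third case, we start the telescoping sum at $j=\lceil r\rceil$, and all bounds below acquire a factor $e^{2r}$.

\emph{Size.} Let $y$ be near one of the segments, with $r=d(x,y)$. At $p_i^j$, the directions to $x$ and $y$ make an angle of at most $Ce^{-\vartheta(j-r)}$. Hence passing from $p_i^{j-1}$ to $p_i^j$ changes $u_{p_i}(y)$ by at most $Ce^{-2\vartheta(j-r)}$. At $y$, the Lipschitz constant of $K$ in these vectors is at most $Ce^{-\vartheta(n-2)r}$, as in \eqref{eq:tail}. Integration over $y$ gives $|D_j|\le Ce^{-2\vartheta j}$ in the first case. In the second case, the first variation formula gives the same bound. Only the curvature bounds were used.

\emph{Derivatives.} Fix a large $N$. Consider the metrics $g_0+h$ on $\hyp^n$, with $h$ small in $C^{N+2}$ and without radial components. Their geodesics are normal graphs over the hyperbolic geodesics with the same endpoints. The linearised operator $\xi\mapsto\xi''-\xi$ is invertible in the supremum norm, uniformly in the length. By the implicit function theorem, the derivatives of $D_j(h,a)$ of order at most $N$ in the variables $h$ and $e^ja$ are bounded by a polynomial in $j$. We interpolate this with the size bound. For $N$ large, the derivatives of order at most $3$ are then at most $Ce^{-(2-\beta/2)j}$. Moreover, $D_j$ depends only on the restriction of $h$ to a bounded neighbourhood $T_j$ of the segments.

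\emph{Small curvature along the segments.} Suppose that $w_j\le\eps_1e^{-\beta j/8}$, for a small constant $\eps_1$. Differentiating \eqref{eq:jacobi} and the geodesic flow, Gronwall's inequality gives
\[ \|D_q^kh_q\|\le Cj^Ce^{kj}w_j\quad(k\le2),\qquad \|h_q-h_q^\lin\|\le Cj^Cw_j^2\]
in $C^{N+2}(T_j)$. After cutting off $h_q$ away from the segments, we can insert it into $D_j(h,a)-D_j(0,a)$. This proves (1) and (3) term by term. It also gives
\begin{equation}\label{eq:linear}
\Lambda_j(qo)=D_j'(h_q^\lin)+O(e^{-(2-\beta)j}w_j^2),
\end{equation}
where the linear functional $D_j'$ is the $h$-derivative at $(0,o)$.

\emph{The remaining case.} Suppose that $w_j>\eps_1e^{-\beta j/8}$. We apply the same interpolation on $\widetilde M$ itself, at the scale $e^{-(1+C\eps)j}$. It gives $|D^k\Lambda_j|\le Ce^{(k-2+\beta/2)j}$. Also, $\|h_q^\lin\|_{C^{N+2}(T_j)}\le Cj^Ce^{C\eps j}$. Inserting a factor $w_j$ or $w_j^2$ now costs at most $Ce^{\beta j/4}$, so (1), (3), and \eqref{eq:linear} hold in this case as well.

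The average of $h_q^\lin$ over the frames at $x$ is rotation invariant, trace-free, and has no radial components. So it is zero, and \eqref{eq:linear} implies (2).

For \eqref{eq:ell}, take $j\approx2\log(1/\eps)$. Truncating at radius $j$ changes $\ell_q$ and $\ell^0$ by $o(\eps)$. On the ball of radius $j$ we have $h_q=O(j^C\eps)$. So the first variation formula for the distance holds with error $O(j^C\eps^2)$, and its main term is $\dot\ell^{\,W}_q+o(\eps)$.
\end{proof}

\section{Efficient cycles are close to smearings}\label{sec:smear}

\subsection{Almost invariant measures}
We use the following result.

\begin{thm}[local spectral gap~{\cite[Theorem~A]{bisg}}]\label{thm:bisg}
Let $\Gamma$ be a countable dense subgroup of a connected simple Lie group $G$ whose adjoint matrices have algebraic entries in some basis. Let $B\subset G$ be compact with non-empty interior. Then there are a finite set $F\subset\Gamma$ and a constant $C$ such that all $f\in L^2(G)$ satisfy
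\[\|f-\textstyle\operatorname{mean}_Bf\|_{L^2(B)}\le C\sum_{s\in F}\|f(\,\cdot\,s)-f\|_{L^2(B)}.\]
\end{thm}

Equip $G$ with a left-invariant Riemannian metric. A measure $\nu$ on $G$ is \emph{$D$-invariant over} $B$ if for each $s\in S$ there is a measure $\pi_s$ on $G\times G$ such that $\int d(qs,q')^2\,d\pi_s\le D^2$ and both marginals differ from $\nu$ on $B$ by mass at most $D^2$. A function $m\ge0$ is \emph{$\delta$-slow} if $m(q')\le Cm(q)$ whenever $d(q,q')\le\delta$.

\begin{lem}[equidistribution]\label{lem:equi}
For every compact $B\subset G$ there are a compact $B'$ and a constant $C$ as follows. If $\nu$ is $D$-invariant over $B'$, there is $\lambda\in[0,C\nu(B')]$ with the following property. Let $0<\delta\le\delta_0\le1$, let $m$ be $\delta_0$-slow, and put
\[ Q:=\lambda\int_{B'}m^2\,dq+\delta_0^{-2}D^2\sup m^2 .\]
Then $\int_Bm^2\,d\nu\le CQ$. If $F$ is supported in $B$ and $\delta^k|D^kF|\le m$ for $k\le2$, then
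\[\Bigl|\int F\,d\nu-\lambda\int F\,dq\Bigr|\le C\delta^{-1}D\sqrt Q.\]
\end{lem}
\begin{proof}
Let $\rho_k$ be a symmetric probability density on $G$ at scale $2^{-k}$, obtained by rescaling the square of a smooth bump function. Put $\nu_k:=\rho_k*\rho_{k+1}*\dots*\nu$. These convolutions commute with right translations.

The squared Hellinger distance $\|\sqrt f-\sqrt{f'}\|_2^2$ is subadditive in $(f,f')$. Between the smoothings of point masses at $q$ and $q'$, it is locally at most $C4^kd(q,q')^2$. So $\sqrt{\nu_k}$ differs from its $S$-translates by at most $C2^kD$ in $L^2$, on a compact set that we can make as large as we like by choosing $B'$. By Lemma~\ref{lem:dense} and Theorem~\ref{thm:bisg}, $\sqrt{\nu_k}$ is within $C2^kD$ of a constant $c_k$ on a large neighbourhood of $B$. Since $\nu_k=\rho_k*\nu_{k+1}$, subadditivity also gives $|c_k-c_{k+1}|\le C2^kD$. With $\lambda:=c_0^2$ we obtain
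\[\|\sqrt{\nu_k}-\sqrt\lambda\|_2\le C2^kD .\]

The first claim follows by taking $2^{-k}\approx\delta_0$, and it also holds on a fixed neighbourhood of $B$. Hence $\int m^2\nu_k\le CQ$ near $B$ for all larger $k$. By Cauchy--Schwarz, $\int m|\nu_k-\lambda|\le C2^kD\sqrt Q$ for these $k$. For $2^{-l}\approx\delta$ we have
\[\int F\,d\nu-\lambda\int F=\int F(\nu_l-\lambda)+\sum_{k\ge l}\int(F-\rho_k*F)(\nu_{k+1}-\lambda).\]
As $|F-\rho_k*F|\le C4^{-k}\delta^{-2}m$, the second claim follows.
\end{proof}

\subsection{The energy estimate}
Let $z$ be an ideal fundamental cycle. Let $\nu$ be the positive part of its restriction to the good tuples, and let $\bar\nu$ be the image of $\nu$ under a transposition. Write $z=\nu-\bar\nu+z'$, so that $|z|=2|\nu|+|z'|$. The \emph{energy} of $z$ is
\[\E:=\int\eta^2\,d\nu+|z'|.\]
We also write $\nu$ for the distribution of the frames of the good tuples.

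Forgetting a vertex kills $z$. So for $s=r_i\circ(k\,l)$, there is a coupling of $\nu$ with itself, up to mass $|z'|$, in which $\sigma'$ arises from $\sigma$ by changing vertex $i$ and swapping the vertices $k,l$. The barycentres of $\sigma$ and $\sigma'$ have bounded distance. An element of $G$ is determined, in a locally Lipschitz way, by the images of $n$ vertices of $o$. Hence Lemma~\ref{lem:expansion}(3) shows that the frames satisfy
\begin{equation}\label{eq:coupling}
d(qs,q')\le C\bigl(\eta(\sigma)+\eta(\sigma')+\err(\sigma)\bigr).
\end{equation}
This holds in every polar chart centred at bounded distance, since such charts differ from each other by isometries up to $O(w_1)$. For even permutations $s$, we have \eqref{eq:coupling} for the obvious coupling.

\begin{prop}\label{prop:energy}
We have
\begin{gather*}
v_n|z|\ge\vol(M)+\E/C-C\|W\|_2^2,\\
D^2:=\E+\int\err^2\,d\nu\le C(\E+\|W\|_2^2).
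\end{gather*}
The $\nu$-mass over a set $A\subset M$ is at most $C(\vol(A')+D^2)$, where $A'$ is the unit neighbourhood of $A$.
\end{prop}
\begin{proof}
\emph{Local mass.} Let $\sigma$ be good, and let $y$ be near one of its rays at depth $r$. The hyperbolic values of the $n$ clustered vectors at $y$ form a uniformly non-degenerate simplex of size $e^{-r}$, and the remaining vector is uniformly transverse to it. By Lemma~\ref{lem:expansion}(3), $K_y(\sigma)<0$ therefore forces $e^{3r}\err(\sigma)\ge\kappa$. By \eqref{eq:tail}, the negative part of $K_y(\sigma)$ has integral at most $C\err(\sigma)^2$. Now \eqref{eq:degree} and Lemma~\ref{lem:gap} give a function $f\ge0$ on $M$ with
\begin{equation}\label{eq:mass}
\nu\bigl(\text{frames over }B(y,\kappa)\bigr)\le C(1+f(y)),\qquad\int_Mf\le CD^2 .
\end{equation}
This proves the last claim.

\emph{Majorants.} Put $\delta_j:=e^{-(1-2\beta)j}$. For a large constant $A$, define
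\[ m_j(q):=\sup_a w_j(a)\exp\bigl(-A\,d(a,qo)/\delta_j\bigr)\le\eps .\]
This function is $\delta_j$-slow. If $d(a,qo)\le k\delta_j$ with $k\ge1$, then the segments of $a$ and $qo$ are $Ck$-close up to time $(1-3\beta)j$. So $w_j(a)^2$ is bounded by $C\int|W|^2$ over the $(3\beta j+Ck)$-neighbourhood of the segments of $qo$. Invariance of Liouville measure yields
\[\int m_j^2\,dq\le C\sum_{k\ge1}e^{-2A(k-1)}j\,e^{n(3\beta j+Ck)}\|W\|_2^2\le Ce^j\|W\|_2^2 .\]
Let $a$ be a good tuple with frame $q$. If $\eta\le\delta_j$, then $w_j\le Cm_j(q)$ on the path from $qo$ to $a$. If $\eta>\delta_j$, then $e^{-(2-\beta)j}\le\eta^2e^{-3\beta j}$. Therefore
\begin{align}
\err(a)&\le C\sum_je^{-j}m_j(q)+C\eps\eta,\label{eq:errbound}\\
\sum_j|\Lambda_j(a)-\Lambda_j(qo)|&\le C\eta\sum_je^{-(1-\beta)j}m_j(q)+C\eps\eta^2.\label{eq:shift}
\end{align}

\emph{Equidistribution.} For $x\in\widetilde M$, use a polar chart at $x$, and let $B$ be the set of frames over the unit ball. By \eqref{eq:coupling}, $\nu$ is $D_x$-invariant over $B'$, where $\int_MD_x^2\,dx\le CD^2$. Lemma~\ref{lem:equi}, with $m=m_j$ and $\delta_0=\delta_j$, gives numbers $\lambda_x$ and $Q_{j,x}$. By \eqref{eq:mass},
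\[ Q_j:=\int_MQ_{j,x}\,dx\le C\bigl(e^j\|W\|_2^2+\eps^2\delta_j^{-2}D^2\bigr),\qquad\int m_j^2\,d\nu\le CQ_j.\]
Consequently,
\[ T:=\sum_je^{-(1-\beta)j}\sqrt{Q_j}\le C(\|W\|_2+\eps D).\]
By \eqref{eq:errbound}, the finite number $D$ is at most $C(\sqrt\E+T)$. For small $\eps$, this gives the bound on $D$.

\emph{Conclusion.} Choose an equivariant family of functions $\chi_x\ge0$, supported in $B(x,1)$ and bounded in $C^2$, with $\int\chi_x\,dx=1$. Apply Lemma~\ref{lem:equi} to $\chi_x\Lambda_j$ with $\delta=e^{-j}$, and integrate over $x$. The chart preserves the fibres of the frame bundle and their Haar measures. So Lemma~\ref{lem:expansion}(2) bounds the terms $\lambda_x\int\chi_x\Lambda_j$. We obtain
\[\Bigl|\int\Lambda_j(qo)\,d\nu\Bigr|\le Ce^{-(1-\beta)j}D\sqrt{Q_j}+Ce^{-(2-\beta)j}Q_j .\]
Together with \eqref{eq:shift} and Lemmas~\ref{lem:hessian} and~\ref{lem:gap}, this gives
\[\vol(M)=\int c\,dz\le v_n|z|-\kappa\E+C(TD+T^2+\eps\E).\]
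Inserting the bounds for $T$ and $D$ proves the first claim.
\end{proof}

\section{An obstruction to matching faces}\label{sec:links}

This section takes place in $\hyp^n$. Put $m:=n-2$ and write $\R^n=\R^2\oplus\R^m$. Fix unit vectors $\omega_0,\omega_1,\omega_2\in\R^2$ with sum $0$. The regular ideal simplices that contain these three vertices are obtained by adding unit vectors of $\R^m$ with pairwise inner products $1/3$. We call such tuples \emph{equilateral}. We orient $\R^m$ so that positive bases give positive simplices.

\subsection{A conservation law in the link of a triangle}
An \emph{edge function} is a continuous symmetric complex function on the equilateral pairs. It is \emph{trivial} if it has the form $F(a,b)+F(b,a)$ with $F$ continuous, and affine in $b$.

Let $\phi$ be a smooth alternating function on $(S^{m-1})^{m-1}$. We call $\phi$ \emph{balanced} if $\delta\phi(e):=\sum_i(-1)^i\phi(e_0,\dots,\widehat{e_i},\dots,e_{m-1})$ vanishes on all equilateral bases. Near these bases we then have
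\[\delta\phi(e)=\sum_{i<k}E_{ik}(e)\bigl(\langle e_i,e_k\rangle-\tfrac13\bigr)\]
with smooth functions $E_{ik}$. For an edge function $\gamma$, we put
\[ L_\phi(\gamma):=\int\sum_{i<k}E_{ik}(e)\,\gamma(e_i,e_k)\,de,\]
where $de$ is the invariant probability measure on the positive equilateral bases.

Let $0\neq p\in\C^m$ be null for the bilinear extension of the inner product. A symmetric polynomial $\Phi(X,Y)$ gives the edge function $\gamma_\Phi(a,b):=\Phi(\langle p,a\rangle,\langle p,b\rangle)$.

\begin{lem}\label{lem:stein}
Let $\Phi$ be homogeneous of degree $8$, with non-zero coefficient at $X^5Y^3$. Then there is a balanced $\phi$ such that $L_\phi$ vanishes on all trivial edge functions and $L_\phi(\gamma_\Phi)\ne0$.
\end{lem}
\begin{proof}
We first compute $L_\phi$. For a real smooth symmetric function $\gamma$ on $(S^{m-1})^2$, integrate $\delta\phi$ over the positive bases against the measure
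\[|\det e|\prod_{i<k}\delta_0\bigl(\langle e_i,e_k\rangle-\tfrac13-s\gamma(e_i,e_k)\bigr)\prod_ide_i ,\]
where $\delta_0$ is the Dirac function. The derivative at $s=0$ is a positive multiple of $L_\phi(\gamma)$. On the other hand, given $e_1,\dots,e_{m-1}$, there are two solutions $e_0^\pm$ of the constraints, one on each side. Integrating out $e_0$ gives each of them the weight $1+sJ+O(s^2)$, where
\[ J:=\sum_{i\ge1}\langle\nabla_{e_0}\gamma(e_0,e_i),e^i\rangle\]
and $(e^i)$ is the dual basis. Since $\phi$ is alternating, $L_\phi(\gamma)$ is a fixed non-zero multiple of $\int\phi\,(J^+-J^-)$, taken over the equilateral $(m-1)$-tuples. Similarly, $\int\phi\,(u^+-u^-)$ is a fixed non-zero multiple of $\int u\,\delta\phi\,de$ for every symmetric function $u$ on the equilateral bases.

Suppose that the lemma fails. We work in the isotypic components of the $\SO(m)$-module of harmonic polynomials of degree $8$, which are finite-dimensional. Then $\gamma_\Phi$ is the sum of a trivial function and a function killed by all $L_\phi$. Both summands can be chosen to be highest weight vectors, like $\gamma_\Phi$. By Frobenius reciprocity, the highest weight functions $F(a,b)$ that are affine in $b$ are spanned by $X^8$, $X^8\langle a,b\rangle$, and $X^7Y$. So we can modify $\Phi$, keeping the coefficient at $X^5Y^3$, so that all $L_\phi$ kill $\gamma_\Phi$.

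By linear duality, $J^+-J^-=u^+-u^-$ for a symmetric highest weight function $u$. As a matrix coefficient, $u$ is a homogeneous polynomial of degree $8$ in the $x_i:=\langle p,e_i\rangle$. We can take this polynomial to be invariant under even permutations, and then it is symmetric because $8<\binom m2$.

Put $\mu:=1/n$ and $y:=\mu\sum_ix_i$. Then $\langle p,e^i\rangle=\frac32(x_i-y)$, so
\[ J=\tfrac32\sum_{i\ge1}\partial_X\Phi(x_0,x_i)\,(x_i-y).\]
Our identity holds on the quadric $\sum_ix_i^2=\mu(\sum_ix_i)^2$, which expresses that $p$ is null. Put $P_k:=\sum_{i\ge1}x_i^k$ and $\alpha:=P_1/(n-1)$. On the quadric,
\[ x_0^\pm=\alpha\pm\xi,\qquad y^\pm=\alpha\pm\mu\xi,\qquad (1-\mu)\,\xi^2=(n-1)\alpha^2-P_2 .\]
Because $m-1\ge8$, the quantities $\alpha,\xi,P_3,\dots,P_8$ are algebraically independent. As a polynomial in these, $J-u$ is even in $\xi$.

On the quadric, $u$ is a polynomial in $y$ and the $P_k+x_0^k$ with $3\le k\le8$, whereas $J$ is affine in $P_3,\dots,P_8$. The coefficients of $P_3P_4$ and $P_3^2$ in $u$ are multiples of $y$ and $y^2$. They are even in $\xi$, so they vanish. Hence the coefficient of the monomial $P_3$ in $J-u$ has the form
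\[ A\,x_0^5+B\,y^5+Z\,x_0^4y,\]
where $Z$ is $-15/2$ times the coefficient of $\Phi$ at $X^5Y^3$. Its terms of order $1$, $3$, and $5$ in $\xi$ give
\[ A+\mu^kB+\tfrac{5-k+k\mu}5\,Z=0\qquad(k=1,3,5).\]
The second difference of these equations reads $\mu(1-\mu^2)^2B=0$. Thus $B=0$, and then $Z=0$, a contradiction.
\end{proof}

\subsection{The Weyl tensor of the tube is detected}
For a bounded field $W$ of Weyl tensors on $\hyp^n$ and $q\in G$, the formula for $\dot\ell^{\,W}_q$ from Section~\ref{sec:straight} makes sense. It restricts to an edge function on $S^{m-1}$.

\begin{lem}\label{lem:detect}
There is a balanced $\phi$ such that $L_\phi$ kills the trivial edge functions and the continuous function $\Theta(q):=L_\phi(\dot\ell^{\,W_*}_q)$ on $H\backslash G$ is not zero.
\end{lem}
\begin{proof}
Put $s:=(n+1)/2$, and let $\Phi$ be the part of degree $8$ of
\begin{equation}\label{eq:generating}
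(X-Y)^2\bigl((1-X)(1-Y)\bigr)^{-s}.
\end{equation}
With $b_i=\binom{s+i-1}i$, its coefficient at $X^5Y^3$ is
\[b_3^2-2b_4b_2+b_5b_1=-\tfrac1{60}\,b_3\,s(s-1)(2s+11)\ne0.\]
Choose $\phi$ by Lemma~\ref{lem:stein}, and suppose that $\Theta=0$. We fix $q$ and move the axis $\hyp^{n-2}$ instead.

Let $y\in S^{n-1}\setminus S^{m-1}$, and use upper half-space coordinates $(x,\zeta)$ with $y=\infty$. Take as axis the hemisphere of large radius $\rho$ about $0$ in the hyperplane $x_1=0$. Near the convex hull of $S^{m-1}$, we can use $(u,\theta)$ as local coordinates for all $g_t$. In these coordinates,
\[ k:=\frac d{dt}\Big|_0g_t=\frac{u^{3-n}}{u^2-1}\,(e_\theta^2-e_u^2),\]
where $e_\theta$ and $e_u$ are the unit covectors.

The function $\dot\ell^{\,W_*}_q$ is the first variation of $\ell_q$ in this family, so we may compute it in these coordinates. Along the ray towards $a\in S^{m-1}$, the tensor $k$ and its derivatives decay exponentially. So the variation of this ray converges to a shift of its parameter and a displacement of its endpoint, both depending only on $a$. By the formula for $\ell^0$, these contribute a trivial edge function. Thus $\dot\ell^{\,W_*}_q(a,b)$ is $\frac12\int k(\dot\gamma,\dot\gamma)$ up to a trivial function, where $\gamma$ runs from $a$ to $b$.

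As $\rho\to\infty$, we have $u\sim\rho/(2\zeta)$ and $(\rho/2)^{n-1}k\to\zeta^{n-3}(dx_1^2-d\zeta^2)$, with dominated convergence along these geodesics. The integral of the limit is $c_1d_1^2|d|^{n-3}-c_2|d|^{n-1}$, where $d=x(a)-x(b)$ and $c_1>0$. We now vary the direction $x_1$ and take differences. It follows that $L_\phi$ kills $Q(d)|d|^{n-3}$ for all trace-free quadratic forms $Q$.

In $\R^{n,1}$, write $\hat y=(1,\sqrt{1-\langle p,p\rangle},0,p)$ for small $p\in\R^m$, and $\hat a=(1,0,0,a)$. Put $X=\langle p,a\rangle$ and $Y=\langle p,b\rangle$. Up to a constant, the function just found is
\[ Q\Bigl(\frac{\hat a}{1-X}-\frac{\hat b}{1-Y}\Bigr)\bigl((1-X)(1-Y)\bigr)^{-(n-3)/2},\]
where $Q$ is a trace-free form on $\hat y^\perp/\hat y$. By analytic continuation, $L_\phi$ also kills it for complex $Q$ and small complex $p$. If $p$ is null, we may take $Q=\langle(0,0,0,p),\cdot\,\rangle^2$, which gives \eqref{eq:generating}. Scaling $p$, we find $L_\phi(\gamma_\Phi)=0$, a contradiction.
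\end{proof}

We fix this $\phi$ from now on.

\subsection{Square integrable cross ratios}
The vertices of a regular ideal simplex carry a unique family of mutually tangent horoballs. For $2\le k\le n$, the group $G$ acts transitively and with compact stabilisers on the $k$-tuples of mutually tangent horoballs. Let $L^2_k\subset L^2(H\backslash G)$ be the space of $H$-invariant functions on such tuples that are square integrable modulo $H$. For a symmetric function $\ell$ on pairs, put
\[\crr\ell\,(a,b,c,d):=\ell(a,b)+\ell(c,d)-\ell(a,c)-\ell(b,d).\]
We call $\gamma\in L^2_4$ a \emph{cross ratio} if its restriction to almost every regular simplex has the form $\crr\ell$, where $\ell$ may depend on the simplex.

\begin{lem}\label{lem:garland}
Every cross ratio is an $L^2$-limit of functions $\crr\ell$ with symmetric $\ell\in L^2_2$.
\end{lem}
\begin{proof}
We use Garland's method~\cite{garland}. Let $\tau$ stand for one or two vertices. Let $\zeta(\tau;b,c)$ be square integrable and a cocycle in the link of $\tau$, i.e., alternating in $(b,c)$ with $\zeta(\tau;c,d)=\zeta(\tau;b,d)-\zeta(\tau;b,c)$. Taking norms gives
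\begin{equation}\label{eq:garland}
\langle\zeta,A\zeta\rangle=\tfrac12\|\zeta\|^2,
\end{equation}
where $A$ averages over the neighbours of the last variable in the link of $(\tau,b)$. This link is a sphere $S^k$ with $k\ge8$. Neighbours have inner product $s=1/2$ if $\tau$ is a vertex, and $s=1/3$ if $\tau$ is an edge.

On harmonics of degree $l$, the operator $A$ acts by the mean of $(s+i\sqrt{1-s^2}\,x_1)^l$ over $x\in S^{k-1}$. This equals $s$ for $l=1$. For $l\ge2$, it has modulus at most $s^2+(1-s^2)/k<1/2$.

If $\tau$ is an edge, \eqref{eq:garland} therefore bounds $\|\zeta\|$ by a multiple of the norm of its mean in the last variable. Up to a constant, this mean is the adjoint of the coboundary. So every cocycle is an $L^2$-coboundary.

If $\tau$ is a vertex, its link is a Euclidean space. Suppose that $\zeta$ is orthogonal to the coboundaries. Then \eqref{eq:garland} forces $\zeta(\tau;b,c)=\langle X(\tau,b),c-b\rangle$. The cocycle identities say that $X(\tau,b)-X(\tau,c)$ is orthogonal to $c-b$, and to $d-c$ for all common neighbours $d$. So it is zero, and $|X|\in L^2(H\backslash G)$ is invariant under a non-compact subgroup. By the Howe--Moore theorem~\cite{howe}, $|X|$ is constant. It vanishes because $H\backslash G$ has infinite volume. Thus every cocycle is a limit of coboundaries.

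Now let $\gamma$ be a cross ratio. On a simplex, choose $\ell$ and put $t_a^{bc}:=\ell(a,b)+\ell(a,c)-\ell(b,c)$. Then $t_a^{bc}-t_a^{bd}$ is a value of $\gamma$. It is alternating in $(a,b)$ and a cocycle in $(c,d)$. Hence it equals $\psi(a,b,c)-\psi(a,b,d)$ for some $\psi\in L^2_3$ that is alternating in $(a,b)$.

By the symmetry of $t_a^{bc}$ in $(b,c)$, the function $\psi(a,b,c)-\psi(a,c,b)$ is a cocycle in the link of $a$. We approximate it by $\chi(a,c)-\chi(a,b)$ with $\chi\in L^2_2$. On each simplex,
\[\psi(a,b,c)+\chi(a,b)-t_a^{bc}\]
is independent of $c$, and it is symmetric in $(b,c)$ up to a small $L^2$-error. Up to such an error, it therefore depends only on $a$ and on the simplex; call it $f(a)$. Symmetrising in $(a,b)$ shows that $\chi(a,b)+\chi(b,a)$ is close to $2\ell(a,b)+f(a)+f(b)$. Applying $\crr$ proves the lemma.
\end{proof}

For a cross ratio $\gamma$, a frame $q$, and an equilateral pair $(a,b)$, put
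\[\gamma^q(a,b):=\frac16\sum_{i\ne k}\gamma(qa,qb,q\omega_i,q\omega_k).\]
The function $q\mapsto L_\phi(\gamma^q)$ is an integral of right translates of $\gamma$ against a finite measure. So it is defined almost everywhere and depends continuously on $\gamma$ in $L^2(H\backslash G)$.

\begin{prop}\label{prop:obstruction}
There is no cross ratio $\gamma$ with $L_\phi(\gamma^q)=\Theta(q)$ for almost all $q$.
\end{prop}
\begin{proof}
The stabiliser of two tangent horoballs is a copy of $\SO(n-1)$ that fixes a geodesic pointwise. We claim that the average $\overline W$ of $W_*$ over such a group is zero. At distance $r>0$ from the geodesic, $\overline W$ is invariant under the isotropy group $\SO(n-2)$. So it is determined by its sectional value $f$ on planes tangent to the orbit. As it is trace-free, its value on mixed planes is $-(n-3)f/2$. The second Bianchi identity then reads $df+(n-1)f\,d\log\sinh r=0$. Hence $f$ is a constant multiple of $\sinh^{1-n}r$. It is bounded, so it is zero.

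Since $\dot\ell^{\,W}_q$ is linear and equivariant in $W$, all averages of $\Theta$ over left translations by these groups vanish. If $\gamma$ existed, then $\Theta$ would lie in $L^2(H\backslash G)$. It would be orthogonal to all right translates of $L^2_2$, and so to $q\mapsto L_\phi((\crr\ell)^q)$ for all symmetric $\ell\in L^2_2$. By Lemma~\ref{lem:garland}, $\Theta$ would be orthogonal to itself. This contradicts Lemma~\ref{lem:detect}.
\end{proof}

\section{Simplicial volume of the examples}\label{sec:proof}

We prove a slightly stronger statement, from which Theorem~\ref{mainthm} follows.

\begin{thm}\label{mainthmgen}
Along the sequence of Proposition~\ref{prop:examples}, we have
\[\frac{v_n\|M\|-\vol(M)}{t^2\vol(\Sigma)}\longrightarrow\infty .\]
\end{thm}
\begin{proof}
Otherwise, along a subsequence, there are ideal fundamental cycles with $v_n|z|\le\vol(M)+O(t^2\vol\Sigma)$. By Proposition~\ref{prop:energy},
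\begin{equation}\label{eq:small}
|z'|+\int(\eta^2+\err^2)\,d\nu=O(t^2\vol\Sigma).
\end{equation}

\emph{The limit measure.} The frame bundles of the tubes project to $H\backslash G$. By Proposition~\ref{prop:energy}, the images of $\nu/\vol(\Sigma)$ are locally bounded. We pass to a weak limit $\nu_\infty$. By \eqref{eq:coupling} and \eqref{eq:small}, it is invariant under $S$, and hence under $G$.

To see that $\nu_\infty\ne0$, let $U$ be the unit tube. Let $E_j$ be the set of good tuples for which $K_y\neq0$ at some lift $y$ of a point of $U$ within distance $j$ of the barycentre. Integrating \eqref{eq:degree} over $U$ and using \eqref{eq:tail} gives
\[\vol(U)\le C|z'|+C\sum_je^{-9j}\nu(E_j).\]
On $E_j$ we have $w_j\ge\kappa|t|$, so $\nu(E_j)=O(e^{4j}\vol\Sigma)$ by \eqref{eq:small}. Thus $\nu(E_j)/\vol(\Sigma)$ is bounded below for some fixed $j$. Since $E_j$ lies over a tube of fixed radius, $\nu_\infty\ne0$.

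\emph{The limit cross ratio.} On quadruples of distinct points of $\partial\widetilde M$, the function $\gamma_M:=\crr\ell_q$ does not depend on the frame $q$ or on its base point. On quadruples in a good tuple, Lemma~\ref{lem:expansion}(3) gives $|\gamma_M|\le C(\eta+\err)$. By \eqref{eq:small}, the images of the measures
\[\frac{\gamma_M(v_0,v_1,v_2,v_3)}{t\vol(\Sigma)}\;\nu\]
subconverge to $\gamma\,\nu_\infty$ for some $\gamma\in L^2(H\backslash G)$.

The couplings for $r_i\circ(k\,l)$ with $i,k,l\ge4$ preserve the first four vertices. Their unmatched mass is $o(|t|\vol\Sigma)$. So $\gamma$ is invariant under these elements, and $\gamma\in L^2_4$ by Lemma~\ref{lem:dense}. Because $\nu$ is invariant under even permutations, the other quadruples give the same function. The linear relations between the values of $\gamma_M$ on one simplex pass to the limit. Hence $\gamma$ is a cross ratio.

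\emph{The limit equation.} For a triple $\tau=(v_0,v_1,v_2)$, the three directions at its barycentre have sum $0$. Let $O_\tau$ be the set of oriented frames $q$ there for which $q\omega_i$ points to $v_i$. It is an $\SO(m)$-orbit. For $q\in O_\tau$ and a further ideal point $v$, let $e(v)$ be the normalised $\R^m$-component of the direction of $v$.

Let $\psi$ be a continuous compactly supported function on $H\backslash G$, viewed as a function on the frames of $M$. Then
\[\int_{O_\tau}\psi(q)\,\delta\phi\bigl(e(v_3),\dots,e(v_n)\bigr)\,dq\]
is a sum of bounded invariant functions of $\sigma$, each of which omits one vertex. (Terms in which some $e(v)$ is undefined are set to $0$.) So its integral against $z$ is zero. It is alternating in $v_3,\dots,v_n$, so its integral against $\nu$ is $O(|z'|)$.

For good $\sigma$, the $\R^2$-components of the directions of $v_3,\dots,v_n$ are $O(\eta+|t|)$, and $(e(v_3),\dots,e(v_n))$ is $O(\eta+|t|)$-close to an equilateral basis. For $a,b\in\{v_3,\dots,v_n\}$, the formula for $\ell^0$ and $\sum_i\omega_i=0$ give
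\[\frac16\sum_{i\ne k\le2}\crr\ell^0\,(a,b,v_i,v_k)=-\tfrac32\bigl(\langle e(a),e(b)\rangle-\tfrac13\bigr)+O(\eta^2+t^2).\]
By \eqref{eq:ell} and Proposition~\ref{prop:examples}, we have $\crr\ell^0=\gamma_M-t\crr\dot\ell^{\,W_*}_q+o(t)$, uniformly on the support of $\psi$.

We insert this into the expansion of $\delta\phi$, integrate against $\nu$, and divide by $t\vol(\Sigma)$. By \eqref{eq:small} and the local mass bound, all error terms tend to $0$. The average of $\crr\dot\ell^{\,W_*}_q(a,b,\omega_i,\omega_k)$ over $i\neq k$ differs from $\dot\ell^{\,W_*}_q(a,b)$ by a trivial edge function. Since $\nu_\infty$ is $G$-invariant and non-zero, the limit is
\[\int_{H\backslash G}\psi(q)\,\bigl(L_\phi(\gamma^q)-\Theta(q)\bigr)\,dq=0 .\]
This holds for all $\psi$, which contradicts Proposition~\ref{prop:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
The manifolds of Proposition~\ref{prop:examples} are Einstein, and their sectional curvatures tend to $-1$. By Theorem~\ref{mainthmgen}, all but finitely many of them satisfy $v_n\|M\|>\vol(M)$.
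\end{proof}

\begin{thebibliography}{99}

\bibitem{bhw} N.~Bergeron, F.~Haglund, D.\,T.~Wise. Hyperplane sections in arithmetic hyperbolic manifolds. \emph{J.\ Lond.\ Math.\ Soc.} 83 (2011).

\bibitem{besse} A.\,L.~Besse. \emph{Einstein manifolds}. Springer, 1987.

\bibitem{bcg} G.~Besson, G.~Courtois, S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom.\ Funct.\ Anal.} 5 (1995).

\bibitem{bisg} R.~Boutonnet, A.~Ioana, A.~Salehi Golsefidy. Local spectral gap in simple Lie groups and applications. \emph{Invent.\ Math.} 208 (2017).

\bibitem{fp} J.~Fine, B.~Premoselli. Examples of compact Einstein four-manifolds with negative curvature. \emph{J.\ Amer.\ Math.\ Soc.} 33 (2020).

\bibitem{garland} H.~Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann.\ of Math.} 97 (1973).

\bibitem{vbc} M.~Gromov. Volume and bounded cohomology. \emph{Publ.\ Math.\ IH\'ES} 56 (1982).

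\bibitem{large} M.~Gromov. Large Riemannian manifolds. In \emph{Curvature and topology of Riemannian manifolds}, Lecture Notes in Math.\ 1201, Springer, 1986.

\bibitem{gt} M.~Gromov, W.\,P.~Thurston. Pinching constants for hyperbolic manifolds. \emph{Invent.\ Math.} 89 (1987).

\bibitem{hm} U.~Haagerup, H.\,J.~Munkholm. Simplices of maximal volume in hyperbolic $n$-space. \emph{Acta Math.} 147 (1981).

\bibitem{hj} U.~Hamenst\"adt, F.~J\"ackel. Negatively curved Einstein metrics on Gromov--Thurston manifolds. Preprint, 2024.

\bibitem{howe} R.\,E.~Howe, C.\,C.~Moore. Asymptotic properties of unitary representations. \emph{J.\ Funct.\ Anal.} 32 (1979).

\bibitem{jungreis} D.~Jungreis. Chains that realize the Gromov invariant of hyperbolic manifolds. \emph{Ergodic Theory Dynam.\ Systems} 17 (1997).

\bibitem{kl} B.~Kleiner, J.~Lott. Notes on Perelman's papers. \emph{Geom.\ Topol.} 12 (2008).

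\bibitem{lpw} C.~L\"oh, C.~Pagliantini, S.~Waeber. Cubical simplicial volume of $3$-manifolds. Preprint, 2015.

\bibitem{openai} OpenAI. An integral scalar curvature bound for real simplicial volume. Preprint, 2026.

\bibitem{soma} T.~Soma. The Gromov invariant of links. \emph{Invent.\ Math.} 64 (1981).

\bibitem{thurston} W.\,P.~Thurston. \emph{The geometry and topology of three-manifolds}. Lecture notes, Princeton, 1979.

\end{thebibliography}

\end{document}
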